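\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Density of values and negative moments of $\zeta(s)$]
{Lower bounds for the density of values and for negative moments of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that the distribution of Hardy's function on $[T,2T]$ is bounded below, on every Borel subset of $[-(\log T)^A,(\log T)^A]$, by a density of the order predicted by random matrix theory. This gives the predicted lower bound for the whole left tail of $\log|\zeta(1/2+it)|$, including its phase transition. We also prove the lower bound in Gonek's conjecture on negative moments in its full range.
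\end{abstract}

\maketitle

\section{\textbf{Introduction and statement of results}}

This paper concerns the value distribution of Hardy's function
\[
Z(t)=e^{i\vartheta(t)}\zeta(1/2+it),\qquad
\vartheta(t)=\Im\log\Gamma\Big(\frac14+\frac{it}{2}\Big)-\frac t2\log\pi .
\]
It is real for real $t$, and $|Z(t)|=|\zeta(1/2+it)|$. Throughout, $T$ is large, $\meas$ is Lebesgue measure, and
\[
L=\log\log T,\qquad g_\lambda(u)=\frac{1}{\sqrt{\pi\lambda}}e^{-u^2/\lambda}.
\]

By Selberg's central limit theorem (see \cite{Ts}), the distribution of $\log|Z(t)|$ for $t\in[T,2T]$ is close to $g_L(u)\,du$ on the scale $\sqrt L$. On finer scales and in the tails, the expected behavior comes from the random matrix model of Keating and Snaith \cite{KS}. A local limit law should hold on bounded intervals; see Kowalski and Nikeghbali \cite{KN}. In the tails, the large deviation principle of Hughes, Keating and O'Connell \cite{HKO} for unitary matrices predicts that $\log|Z(t)|$ is near $xL$ with frequency $(\log T)^{-I(x)+o(1)}$, where
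\begin{equation}\label{rate}
I(x)=\begin{cases}x^2 & \text{if } x\ge -1/2,\\ -x-1/4 & \text{if } x\le -1/2.\end{cases}
\end{equation}
The transition at $x=-1/2$ is caused by the zeros.

Recent work has dealt mostly with the right tail. Let $V\sim xL$. Arguin and Bailey \cite{AB1} proved that the frequency of $\log|Z(t)|>V$ is $\ll g_L(V)$ for $0<x<2$. They obtained a lower bound slightly off the critical line in \cite{AB2}, and Arguin and Creighton \cite{AC} proved the lower bound $\gg g_L(V)$ on the line for every $x>0$. To our knowledge, lower bounds of the predicted order have not been available for the left tail on the critical line, or for arbitrarily short intervals. We obtain all of these bounds from one inequality.

For a Borel set $B\subset\RR$, put
\[
\mathscr S(T,B)=\{t\in[T,2T] : Z(t)\in B\},
\]
and define
\begin{equation}\label{def_f}
f_T(y)=\frac12\int_{\log|y|}^{\infty}e^{-u}g_L(u)\,du
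=\frac{(\log T)^{1/4}}{2}\int_{\log|y|+L/2}^{\infty}g_L(u)\,du .
\end{equation}

\begin{theorem}\label{thm1}
Let $A\ge1$ be fixed. There is a constant $a_1=a_1(A)>0$ such that, for all large $T$ and all Borel sets $B\subset[-(\log T)^A,(\log T)^A]$,
\[
\frac1T\meas\mathscr S(T,B)\ge a_1\int_B f_T(y)\,dy .
\]
\end{theorem}

The function $f_T$ is the density of the product of a uniform variable on $[-1,1]$ and an independent variable whose logarithm has density $g_L$. Its $s$-th absolute moment is $(\log T)^{s^2/4}/(1+s)$. The moments in the model of \cite{KS} have the same growth and the same first singularity, a simple pole at $s=-1$. Theorem \ref{thm1} is therefore expected to be sharp apart from the value of $a_1$. Taking $B=\pm[e^V,e^{V+\Delta}]$ and using the two expressions in \eqref{def_f}, we obtain the following.

\begin{corollary}\label{cor1}
Let $A\ge 1$ be fixed. Uniformly for $0<\Delta\le1$,
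\begin{multline*}
\frac1T\meas\{t\in[T,2T] : V\le\log|\zeta(1/2+it)|\le V+\Delta\}\\
\gg_A\begin{cases}\Delta\, L^{-1/2}e^{-V^2/L} & \text{if } |V|\le AL,\\
\Delta\, e^{V}(\log T)^{1/4} & \text{if } V\le -L/2.\end{cases}
\end{multline*}
The same bounds hold if the sign of $Z(t)$ is also prescribed.
\end{corollary}

This proves the lower bound half of the large deviation principle \eqref{rate} for every real $x$. It also shows that $|\zeta(1/2+it)|\le\delta$ with frequency $\gg\delta(\log T)^{1/4}$ whenever $0<\delta\le(\log T)^{-1/2}$. Apart from the constants, Theorem \ref{thm1} contains the bound of \cite{AC} quoted above, and the theorem of Gonek and Ivi\'c \cite{GI} that each sign of $Z(t)$ occurs with positive frequency.

We do not prove the corresponding upper bounds. They seem to be much harder in the left tail: letting $V\to-\infty$, an upper bound matching Corollary \ref{cor1} would imply that every zero of $Z(t)$ in $(T,2T)$ is simple.

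We deduce Theorem \ref{thm1} from the next proposition. It says that $Z(t)$ passes between values of size $e^u$ and opposite signs, at a controlled speed, with the Gaussian frequency of $u$.

\begin{proposition}\label{prop1}
Let $A\ge1$ be fixed, and put $h=3\pi/\log T$. There are constants $0<a_2\le1\le a_3$, depending only on $A$, with the following property. For large $T$ and $|u|\le AL$, there is a set $\mc E_u\subset[T,2T-1]$ with $\meas\mc E_u\ge a_2Tg_L(u)$ such that every $t\in\mc E_u$ satisfies
\begin{gather*}
Z(t)Z(t+h)<0,\qquad \min\{|Z(t)|,|Z(t+h)|\}\ge a_2e^u,\\
\max_{|z|\le20}\Big|\zeta\Big(\frac12+it+\frac{z}{\log T}\Big)\Big|\le a_3e^u .
\end{gather*}
\end{proposition}

We turn to the right of the critical line. For $k>0$ and $0<\alpha\le1$, let
\[
I_{-k}(\alpha,T)=\frac1T\int_T^{2T}|\zeta(1/2+\alpha+it)|^{-2k}\,dt ,
\]
where the value $+\infty$ is allowed. Gonek \cite{Go} conjectured that $I_{-k}(\alpha,T)$ has the order of
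\[
\mathscr I_k(\alpha,T)=\begin{cases}
\alpha^{-k^2} & \text{if } \alpha\log T\ge1,\\
(\log T)^{k^2} & \text{if } \alpha\log T\le1,\ k<1/2,\\
(\log T)^{k^2}\log\dfrac{e}{\alpha\log T} & \text{if } \alpha\log T\le1,\ k=1/2,\\
(\log T)^{k^2}(\alpha\log T)^{1-2k} & \text{if } \alpha\log T\le1,\ k>1/2.
\end{cases}
\]

\begin{theorem}\label{thm2}
Let $k>0$ be fixed. For large $T$, uniformly in $0<\alpha\le1$, we have
\[
I_{-k}(\alpha,T)\gg_k\mathscr I_k(\alpha,T).
\]
\end{theorem}

Gonek proved the first two cases of this bound under the Riemann Hypothesis; see \cite{BF}, \cite{BFH} for recent accounts. The last two cases appear to be new even under that hypothesis. Closely related to their limit as $\alpha\to0$ are the conditional lower bounds of Heap, Li and Zhao \cite{HLZ} for negative moments of $\zeta'(\rho)$. In the other direction, Bui, Florea and Heycock \cite{BFH} proved Gonek's upper bound for $k<1/2$ and $1/\log T\ll\alpha=o(1)$ under the Riemann Hypothesis. For $k\ge3/2$ and $\alpha\log T\to0$, close pairs of zeros are expected to make $I_{-k}(\alpha,T)$ larger than Gonek's prediction (see \cite{FK}, \cite{BF}), and our method does not detect them.

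The case $\alpha\log T\le1$ of Theorem \ref{thm2} follows from Proposition \ref{prop1}. For larger $\alpha$ we use the following counterpart.

\begin{proposition}\label{prop2}
Let $A\ge1$ be fixed. There are positive constants $a_4$, $\alpha_0$, depending only on $A$, such that for large $T$, $1/\log T\le\alpha\le\alpha_0$ and $|u|\le A\log(1/\alpha)$,
\[
\frac1T\meas\{t\in[T,2T] : |\zeta(1/2+\alpha+it)|\le e^u\}\ge a_4\,g_{\log(1/\alpha)}(u).
\]
\end{proposition}

For $u=-x\log(1/\alpha)$ with $0<x<1/2$ and $\alpha=o(1)$, an upper bound of the same order is proved in \cite{BFH} under the Riemann Hypothesis. Proposition \ref{prop2} shows that it is sharp.

We end the introduction with an outline of the method. We weight $t$ by a short polynomial in the $p^{\pm it}$ which confines the logarithm of a partial Euler product to $u+O(1)$, and we evaluate mean values in a tilted random model. Such tilting was applied to large deviations of $\zeta(s)$ by Radziwi\l\l{} \cite{Ra}. Our weight is built from truncated exponentials over blocks of primes, as in Harper \cite{Ha}, Radziwi\l\l{} and Soundararajan \cite{RS}, and Heap and Soundararajan \cite{HS}. The localization of prime sums by Dirichlet polynomials is due to Arguin, Bourgade and Radziwi\l\l{} \cite{ABR}. Under this weight we show that $Z(t)$ and $Z(t+h)$ are negatively correlated, a way of finding sign changes that goes back to Atkinson \cite{At}. Passing from a correlation to a measure requires a higher moment, for which \cite{AC} uses the twisted fourth moment of $\zeta(s)$. We instead remove from $Z(t)$ a piece with small mean square. The rest is short enough for its fourth moment to follow from the mean value theorem. Finally, continuity turns each sign change into a contribution to the density at every intermediate level.

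\section{\textbf{Preliminaries}}

This section contains the construction of the weight and the mean value estimates for it.

Let $(\omega_p)_p$ be independent and uniformly distributed on the unit circle, and extend $\omega(p)=\omega_p$ completely multiplicatively. We write $\EE$ for expectation and $\|F\|=(\EE|F|^2)^{1/2}$. For a function $F$ of $(\omega_p)$, we denote by $F(t)$ its value at $\omega_p=p^{-it}$. A \emph{polynomial of height $H$} is a linear combination of the functions $\omega(a)\overline{\omega(b)}$ with $(a,b)=1$ and $ab\le H$. A product of polynomials of heights $H_1$ and $H_2$ has height $H_1H_2$.

\begin{lemma}\label{MV}
If $F_1$, $F_2$ are polynomials of height $H$, then
\[
\frac1T\int_T^{2T}F_1(t)\overline{F_2(t)}\,dt=\EE[F_1\overline{F_2}]+O\Big(\frac HT\|F_1\|\|F_2\|\Big).
\]
\end{lemma}

\begin{proof}
Montgomery and Vaughan \cite{MV1} proved that
\[
\int_T^{2T}\Big|\sum_r c_re^{i\lambda_rt}\Big|^2dt=(T+O(\delta^{-1}))\sum_r|c_r|^2
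\]
if the real numbers $\lambda_r$ are $\delta$-separated. Let $a/b\ne a'/b'$ with $ab,a'b'\le H$. If $ab'$ and $a'b$ are within a factor $2$ of each other, then both are at most $2H$. Hence $|\log(ab'/a'b)|\ge1/(2H)$ in all cases. This proves the lemma for $F_1=F_2$. The general case follows by normalizing and polarizing.
\end{proof}

Fix $A\ge1$. Implied constants may depend on $A$, and any other dependence is indicated. Let $X$ be large in terms of $A$, and put
\[
J=\lfloor\log\log X\rfloor,\qquad \lambda=\sum_{p\le X}\frac1p=J+O(1).
\]
For $1\le j<J$, let $\mc P_j$ be the set of primes in $(X^{e^{-j}},X^{e^{1-j}}]$, and let $\mc P_J$ be the set of primes up to $X^{e^{1-J}}$. Then $\sum_{p\in\mc P_j}1/p\asymp1$ for each $j$. Define
\begin{gather*}
P_j=\Re\sum_{p\in\mc P_j}\Big(\frac{\omega_p}{\sqrt p}+\frac{\omega_p^2}{2p}\Big),\qquad P=\sum_{j\le J}P_j,\\
\zeta_X(z)=\prod_{p\le X}\Big(1-\frac{\omega_p}{p^{1/2+z}}\Big)^{-1}.
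\end{gather*}
We have $|\zeta_X(0)|\asymp e^P$, and by independence
\begin{equation}\label{basic}
\EE P_j=0,\qquad \EE P_j^2\asymp1,\qquad \EE e^{a|P_j|}\ll_a1 .
\end{equation}

Fix a smooth function $\varphi$ supported in $(-1,1)$ such that
\[
\phi(x)=\int_\RR\varphi(\xi)e^{i\xi x}\,d\xi>0\qquad\text{for all }x\in\RR .
\]
For example, take $\varphi(\xi)=e^{-\xi^2}(\varphi_0*\varphi_0)(\xi)$, where $\varphi_0\ne0$ is smooth, real, even and supported in $(-1/2,1/2)$. Let $|u|\le A\lambda$, and put
\[
\nu=\frac u\lambda,\qquad \mc M=\frac{e^{\nu^2\lambda}}{\sqrt\lambda},\qquad
\Pi=1+(P-u)^2+\sum_{j\le J}\frac{P_j^2}{j^2}.
\]
Let $\ell$ be a positive integer and $E_n(x)=\sum_{r=0}^nx^r/r!$. For $m\in\{0,1,2\}$, we define
\[
D_m=\int_\RR\varphi(\xi)e^{-i\xi u}\prod_{j\le J}E_{\ell j}\big((\nu-m+i\xi)P_j\big)\,d\xi .
\]
Since $\sum_j je^{1-j}<3$, this is a polynomial of height $X^{6\ell}$. Also, $\Pi$ is a sum of squares of real polynomials of height $X^2$. Put $R=A+4$.

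\begin{lemma}\label{pointwise}
Let $\Xi=\prod_{j\le J}(1+e^{4R|P_j|-\ell j})-1$. At every point $(\omega_p)$, we have
\begin{equation}\label{pw1}
D_m=e^{(\nu-m)P}\Big(\phi(P-u)+O\Big(\frac{\Xi}{(1+|P-u|)^2}\Big)\Big).
\end{equation}
Moreover, for each $K\ge1$ there is $\ell_0(A,K)$ such that, if $\ell\ge\ell_0(A,K)$ and $\Pi\le K^2$, then
\begin{equation}\label{pw2}
\frac{|D_m|^2}{\mc M}\asymp_K\frac{e^{-2mu}}{g_\lambda(u)} .
\end{equation}
\end{lemma}

\begin{proof}
For complex $x$, we have
\[
|E_n(x)e^{-x}-1|\le e^{|x|-n}\sum_{r>n}\frac{(e|x|)^r}{r!}\le e^{4|x|-n}.
\]
Hence the entire function $H(z)=\prod_jE_{\ell j}(zP_j)e^{-zP_j}-1$ satisfies $|H(z)|\le\Xi$ for $|z|\le R$. By Cauchy's estimate, $H$, $H'$ and $H''$ are $O(\Xi)$ at $z=\nu-m+i\xi$ for $|\xi|\le1$. Now
\[
e^{-(\nu-m)P}D_m-\phi(P-u)=\int_\RR\varphi(\xi)H(\nu-m+i\xi)e^{i\xi(P-u)}\,d\xi .
\]
Estimating this trivially if $|P-u|\le1$, and integrating by parts twice otherwise, we obtain \eqref{pw1}.

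If $\Pi\le K^2$, then $|P-u|\le K$ and $|P_j|\le Kj$. Therefore $\Xi\le\prod_{j\ge1}(1+e^{(4RK-\ell)j})-1$, which tends to $0$ as $\ell\to\infty$. Since $\phi$ is positive, we get $|D_m|\asymp_Ke^{(\nu-m)u}$ for large $\ell$. This gives \eqref{pw2}, because $\mc Me^{-2\nu u}=\sqrt\pi\,g_\lambda(u)$.
\end{proof}

We use the Berry--Esseen theorem in the following form \cite[Section XVI.5]{Fe}. Suppose that independent variables have total variance $s^2$, and that their third absolute central moments have sum $\varrho$. Then the distribution function of their sum differs by $O(\varrho/s^3)$ from that of the Gaussian with the same mean and variance.

\begin{lemma}\label{smallball}
For $j\le J$, let $Y_j>0$ be a function of $(\omega_p)_{p\in\mc P_j}$ with $\EE Y_j^2\le C$ and $\EE Y_j^{-1}\le C$. Then
\[
\EE\Big[(1+|P-u|)^{-2}\prod_{j\le J}Y_j\Big]\ll_C\frac1{\sqrt\lambda}\prod_{j\le J}\EE Y_j .
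\]
\end{lemma}

\begin{proof}
We have $\EE Y_j\asymp_C1$. Under the probability measure with density $\prod_j(Y_j/\EE Y_j)$, the $P_j$ are still independent. Their third absolute moments are $O_C(1)$, by \eqref{basic} and the Cauchy--Schwarz inequality.

By H\"older's inequality and \eqref{basic}, $\EE|P_j|\ge(\EE P_j^2)^{3/2}(\EE P_j^4)^{-1/2}\gg1$. Since $\EE P_j=0$, every real $a$ satisfies
\[
\EE|P_j|\le2\,\EE|P_j-a|\le2\big(C\,\EE[Y_j(P_j-a)^2]\big)^{1/2}.
\]
So each $P_j$ has variance $\gg_C1$ under the new measure. By the Berry--Esseen theorem, the new probability that $P$ lies in any given interval of length $1$ is $O_C(J^{-1/2})$. Summing over such intervals proves the lemma.
\end{proof}

\begin{lemma}\label{model}
There are constants $C_0$ and $\ell_1$, depending only on $A$, with the following properties. For $m\in\{0,1,2\}$, $\ell\ge1$ and $|\Re z|\le1/\log X$,
\begin{gather}
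\EE\big[\Pi\,|D_m|^2|\zeta_X(z)|^{2m}\big]\ll\mc M\,(2+|z|\log X)^{C_0},\label{upper}\\
\EE|D_m|^2\ll(\log X)^{C_0}.\label{crude}
\end{gather}
If $\ell\ge\ell_1$, then also
\begin{equation}\label{lower}
\EE\big[|D_m|^2|\zeta_X(0)|^{2m}\big]\gg\mc M .
\end{equation}
The implied constants do not depend on $\ell$.
\end{lemma}

\begin{proof}
Put $\kappa=\nu-m$ and $\Omega=\prod_j(1+e^{4R|P_j|-j})$. Since $e^{-\ell j}\le e^{1-\ell}e^{-j}$, expanding the product shows that $\Xi\le e^{1-\ell}\Omega$. So \eqref{pw1} gives
\begin{equation}\label{Dbound}
|D_m|\ll\Omega\,e^{\kappa P}(1+|P-u|)^{-2}.
\end{equation}
We also have $\Pi\le(1+|P-u|)^2\sum_{n\le J}(1+P_n^2)/n^2$. Hence \eqref{upper} will follow if we show, uniformly in $n\le J$, that
\begin{equation}\label{upper2}
\EE\bigg[\frac{(1+P_n^2)\,\Omega^2e^{2\kappa P}|\zeta_X(z)|^{2m}}{(1+|P-u|)^2}\bigg]\ll\mc M\,(2+|z|\log X)^{C_0}.
\end{equation}

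Let
\[
Q_j=e^{2\kappa P_j}\prod_{p\in\mc P_j}|1-\omega_pp^{-1/2-z}|^{-2m}.
\]
The logarithm of the factor of $Q_j$ at $p$ is
\[
\frac{2\Re\big((\kappa+mp^{-z})\omega_p\big)}{\sqrt p}+\frac{\Re\big((\kappa+mp^{-2z})\omega_p^2\big)}{p}+O(p^{-3/2}),
\]
and $|p^{-z}|\le e$. By Taylor expansion, for real $a$ with $|a|\le4$,
\begin{equation}\label{Qmoment}
\EE Q_j^a=\exp\Big(\sum_{p\in\mc P_j}\Big(\frac{a^2|\kappa+mp^{-z}|^2}{p}+O(p^{-3/2})\Big)\Big)\asymp1 .
\end{equation}
Let $Y_j=Q_j(1+e^{4R|P_j|-j})^2$, with the extra factor $1+P_n^2$ when $j=n$. By \eqref{basic}, \eqref{Qmoment} and the Cauchy--Schwarz inequality, the $Y_j$ satisfy the hypotheses of Lemma \ref{smallball}. In the same way, $\EE Y_n\ll\EE Q_n$, and $\EE Y_j=(1+O(e^{-j}))\EE Q_j$ for $j\ne n$. Thus the left side of \eqref{upper2} is
\[
\ll\frac1{\sqrt\lambda}\exp\Big(\sum_{p\le X}\frac{|\kappa+mp^{-z}|^2}{p}\Big).
\]
Here $|\kappa+mp^{-z}|^2=\nu^2+O(\min\{1,|z|\log p\})$, and Mertens' estimates give
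\[
\sum_{p\le X}\frac{\min\{1,|z|\log p\}}{p}\le\log(2+|z|\log X)+O(1).
\]
This proves \eqref{upper2}. The bound \eqref{crude} follows from \eqref{Dbound}, since each of the $J$ blocks contributes a factor $O(1)$ to $\EE[\Omega^2e^{2\kappa P}]$.

For \eqref{lower}, recall that $|\zeta_X(0)|\asymp e^P$. By \eqref{pw1} and \eqref{upper2} with $z=0$,
\[
\|D_me^{mP}\|\ge\|e^{\nu P}\phi(P-u)\|-O(e^{-\ell}\sqrt{\mc M}).
\]
As in \eqref{Qmoment}, we have $\EE e^{2\nu P}\asymp e^{\nu^2\lambda}$. Under the probability measure with density proportional to $e^{2\nu P}$, the contributions of the primes to $P$ are independent. That of $p$ is $O(p^{-1/2})$, with mean $\nu/p+O(p^{-3/2})$ and variance $1/(2p)+O(p^{-3/2})$. So $P$ has mean $u+O(1)$ and variance $\lambda/2+O(1)$, and the error in the Berry--Esseen theorem is $O(\lambda^{-3/2})$. As $X$ is large, the event $|P-u|\le1$ has new probability $\gg\lambda^{-1/2}$. Hence $\|e^{\nu P}\phi(P-u)\|^2\gg\mc M$, and \eqref{lower} follows for large $\ell$.
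\end{proof}

From now on, let $X\le T$ and $x_n=\log n/\log T$. By a \emph{cutoff} we mean a smooth complex function $w$ on $\RR$ which vanishes on $[3/5,\infty)$. We put
\[
S_{w,\beta}=\sum_{n\ge1}\frac{\omega(n)}{n^{1/2+\beta}}w(x_n),\qquad S_w=S_{w,0}.
\]
These sums involve only the values of $w$ on $[0,\infty)$. A constant implied by $\ll_w$ depends on $w$ only through bounds on $[-1,1]$ for $w$ and finitely many of its derivatives.

When $X=T^\e$, the symbol $o(1)$ denotes a quantity which is arbitrarily small, uniformly in $u$, if $\e$ is small enough and then $T$ is large enough. Here $A$, $\ell$ and the cutoffs are regarded as fixed.

\begin{lemma}\label{sums}
For $m\in\{1,2\}$, $0\le\beta\le1/\log X$ and any cutoff $w$,
\begin{equation}\label{Supper}
\EE\big[\Pi\,|D_m|^2|S_{w,\beta}|^{2m}\big]\ll_w\mc M\prod_{X<p\le T}\Big(1+\frac1{p^{1+2\beta}}\Big)^{m^2}.
\end{equation}
Suppose further that $X=T^\e$ and $\ell\ge\ell_1$, and put $\mc N=e^{-\gamma}\e^{-1}\|D_1\zeta_X(0)\|^2$, where $\gamma$ is Euler's constant. Then $\mc N\asymp\mc M/\e$, and for cutoffs $w_1$, $w_2$,
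\begin{equation}\label{Smain}
\frac1{\mc N}\EE\big[|D_1|^2S_{w_1}\overline{S_{w_2}}\big]=\int_0^\infty w_1(x)\overline{w_2(x)}\,dx+o(1).
\end{equation}
\end{lemma}

\begin{proof}
After multiplying by a fixed smooth function equal to $1$ on $[0,\infty)$, we may assume that the cutoffs vanish on $(-\infty,-1]$. Then $w(x)=\int_\RR\widehat w(y)e^{-ixy}\,dy$ with $\widehat w$ rapidly decreasing, and
\[
S_{w,\beta}=\int_\RR\widehat w(y)\,\zeta_T\Big(\beta+\frac{iy}{\log T}\Big)\,dy .
\]
By H\"older's inequality,
\[
|S_{w,\beta}|^{2m}\ll_w\int_\RR|\widehat w(y)|\,\Big|\zeta_T\Big(\beta+\frac{iy}{\log T}\Big)\Big|^{2m}dy .
\]
The variables $\omega_p$ with $X<p\le T$ are independent of $\Pi$, $D_m$ and $\zeta_X$. Each of them contributes a factor $1+m^2p^{-1-2\beta}+O(p^{-2})$ to the expectation. So \eqref{Supper} follows from \eqref{upper}.

Now let $X=T^\e$. The estimate $\mc N\asymp\mc M/\e$ follows from Lemma \ref{model}. Let $r$ run over the positive integers up to $T$ with no prime factor $\le X$. Then
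\[
S_w=\sum_r\frac{\omega(r)}{\sqrt r}F_w(x_r),\qquad
F_w(x)=\int_\RR\widehat w(y)e^{-ixy}\zeta_X\Big(\frac{iy}{\log T}\Big)\,dy .
\]
Cauchy's formula on a circle of radius $1/\log X$ and \eqref{upper} give
\[
\|D_1\zeta_X'(iv)\|\ll\sqrt{\mc M}\,(\log X)(3+|v|\log X)^{C_0}\qquad(v\in\RR).
\]
Integrating from $0$ to $y/\log T$, and then against $|\widehat w(y)|$, we obtain
\[
\big\|D_1\big(F_w(x)-w(x)\zeta_X(0)\big)\big\|\ll_w\e\sqrt{\mc M}
\]
uniformly in $x$. Put $f=w_1\overline{w_2}$. The $\omega(r)$ are orthonormal and independent of $(\omega_p)_{p\le X}$, and $\sum_r1/r\ll1/\e$. Hence
\[
\EE\big[|D_1|^2S_{w_1}\overline{S_{w_2}}\big]=\|D_1\zeta_X(0)\|^2\Big(\sum_r\frac{f(x_r)}{r}+O_{w_1,w_2}(1)\Big).
\]

The number of integers up to $X^v$ with no prime factor $\le X$ is $\ll X^v/\log X$ for $v\ge1$. For fixed $v>1$, it is asymptotic to $b(v)X^v/\log X$ as $X\to\infty$. Here $b$ is Buchstab's function, which is bounded and tends to $e^{-\gamma}$; see \cite[Section 7.2]{MV2}. By partial summation and dominated convergence,
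\[
\lim_{T\to\infty}\sum_r\frac{f(x_r)}r=f(0)+\frac1\e\int_\e^\infty f(x)\,b(x/\e)\,dx .
\]
The last integral tends to $e^{-\gamma}\int_0^\infty f(x)\,dx$ as $\e\to0$, and \eqref{Smain} follows.
\end{proof}

Finally, we need an approximate functional equation whose cutoff is smooth in the variable $x_n$. Put $\eta=10^{-5}$. Fix a smooth even function $\psi\ge0$, supported in $[-\eta,\eta]$ and of integral $1$, and let
\[
v_\tau(x)=\int_{x-\tau}^\infty\psi(y)\,dy,\qquad \tau(t)=\frac{\log(t/2\pi)}{2\log T}.
\]
We write the functional equation as $\zeta(s)=\chi(s)\zeta(1-s)$.

\begin{lemma}\label{AFE}
Let $s=\sigma+it$ with $2/5\le\sigma\le3/5$ and $T/2\le t\le3T$. Then
\[
\zeta(s)=\sum_n\frac{v_{\tau(t)}(x_n)}{n^s}+\chi(s)\sum_n\frac{v_{\tau(t)}(x_n)}{n^{1-s}}+O(T^{-1/4}).
\]
\end{lemma}

\begin{proof}
Let $N=\sqrt{t/2\pi}$ and $G(z)=\int_\RR\psi(x)T^{xz}\,dx$. The function $G$ is even and entire, and $G(0)=1$. For $|\Re z|\le1$ and any $a>0$, we have $G(z)\ll_aT^\eta(1+|z|)^{-a}$. By Mellin inversion, the first sum in the lemma equals
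\[
\frac1{2\pi i}\int_{(1)}\zeta(s+z)N^zG(z)\frac{dz}z .
\]
Move the contour to $\Re z=-1$. The pole at $0$ gives $\zeta(s)$, and the pole at $1-s$ gives $O(T^{-1})$. Replacing $z$ by $-z$, we see that $\zeta(s)$ minus the first sum is
\[
\frac1{2\pi i}\int_{(1)}\chi(s-z)\zeta(1-s+z)N^{-z}G(z)\frac{dz}z+O(T^{-1}).
\]
For $|z|\le T^{1/4}$ on this line, Stirling's formula gives
\[
\chi(s-z)=\chi(s)N^{2z}\big(1+O(|z|^2/T)\big),\qquad|\chi(s)|\ll T^{1/2-\sigma}.
\]
The range $|z|>T^{1/4}$ is negligible by the decay of $G$. So we may replace $\chi(s-z)$ by $\chi(s)N^{2z}$ with an error $O(T^{\eta-\sigma})$. The resulting integral is the second term in the lemma.
\end{proof}

In this lemma $|\tau(t)-1/2|\le2/\log T$. We remove the dependence of the cutoff on $t$ as follows. If $w_\tau$ is a family of cutoffs which is smooth in $(\tau,x)$, then
\begin{equation}\label{freeze}
\sup_{|\tau-\frac12|\le\frac2{\log T}}\big|S_{w_\tau,\beta}-S_{w_{1/2},\beta}\big|^2
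\le\frac4{\log T}\int_{|\tau-\frac12|\le\frac2{\log T}}\big|S_{\partial_\tau w_\tau,\beta}\big|^2\,d\tau .
\end{equation}

\section{\textbf{Proofs of Proposition \ref{prop1} and Theorem \ref{thm1}}}

\begin{proof}[Proof of Proposition \ref{prop1}]
We shall choose $K$, $\ell$ and $\e$ in this order, each depending only on $A$. For the moment, let $\ell\ge\ell_1$, $0<\e\le\eta/(6\ell+2)$ and $X=T^\e$. Then $\lambda=L+O_\e(1)$, so $|u|\le2A\lambda$ for large $T$. We use Section 2 with $2A$ in place of $A$.

The product of $D_m$ with any polynomial of height $X^2$ has height $T^\eta$. For a function $F$ on $[T,2T]$, put
\[
\langle F\rangle=\frac1{T\mc N}\int_T^{2T}F(t)|D_1(t)|^2\,dt .
\]
Since $S_w$ has height $T^{3/5}$, Lemmas \ref{MV} and \ref{sums} give
\begin{equation}\label{real}
\langle S_{w_1}\overline{S_{w_2}}\rangle=\int_0^\infty w_1\overline{w_2}\,dx+o(1),\qquad
\langle\Pi\,|S_w|^2\rangle\ll_w1 .
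\end{equation}
The last implied constant is independent of $\ell$ and $\e$. By \eqref{crude}, we also have $\langle T^{-1/2}\rangle=o(1)$, so the error term of Lemma \ref{AFE} will be harmless.

Fix a cutoff $w_0$ with $0\le w_0\le1$ which equals $1$ on $[0,1/2-3\eta]$ and vanishes on $[1/2-2\eta,\infty)$. For any cutoff $w$, write $w^*(x)=w(x)e^{-3\pi ix}$, so that $S_w(t+h)=S_{w^*}(t)$. Define
\begin{align*}
Z_0(t)&=2\Re\big(e^{i\vartheta(t)}S_{w_0}(t)\big), & r_0(t)&=Z(t)-Z_0(t),\\
Z_1(t)&=Z_0(t+h), & r_1(t)&=Z(t+h)-Z_1(t).
\end{align*}

We first compute the correlations of $Z_0$ and $Z_1$. For $\delta,\delta'\in\{0,h\}$, we claim that
\begin{equation}\label{osc}
\big\langle e^{i\vartheta(t+\delta)+i\vartheta(t+\delta')}S_{w_0}(t+\delta)S_{w_0}(t+\delta')\big\rangle=o(1).
\end{equation}
The polynomial $D_1$ has at most $T^{2\eta}$ terms. By \eqref{crude}, the absolute values of the coefficients of $|D_1|^2$ therefore have sum $O(T^{3\eta})$. So
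\[
|D_1(t)|^2S_{w_0}(t+\delta)S_{w_0}(t+\delta')=\sum_qc_qq^{-it},\qquad\sum_q|c_q|\ll T^{1/2+3\eta},
\]
where $q$ runs over positive rationals not exceeding $T^{1-2\eta}$. The function $\vartheta'(t)=\frac12\log(t/2\pi)+O(t^{-2})$ is increasing for large $t$. Hence the phase $\vartheta(t+\delta)+\vartheta(t+\delta')-t\log q$ has an increasing derivative, which is at least $\eta\log T$ on $[T,2T]$. By the first derivative test, each $q$ contributes $O(|c_q|)$ to the integral. This proves \eqref{osc}.

We have $\vartheta(t+h)-\vartheta(t)=3\pi/2+O(1/\log T)$. From \eqref{real} and \eqref{osc}, we obtain
\begin{equation}\label{corr}
\begin{split}
\langle Z_0Z_1\rangle&=2\int_0^\infty w_0(x)^2\cos\big(3\pi(x-\tfrac12)\big)\,dx+o(1)\\
&\le-\frac2{3\pi}+6\eta+o(1)\le-0.21+o(1),
\end{split}
\end{equation}
and
\begin{equation}\label{var}
\langle Z_j^2\rangle=2\int_0^\infty w_0(x)^2\,dx+o(1)\le1+o(1)\qquad(j=0,1).
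\end{equation}

Next we bound the remainders. Since $\chi(1/2+it)=e^{-2i\vartheta(t)}$, Lemma \ref{AFE} gives
\[
|r_0(t)|\le2\,|S_{v_{\tau(t)}-w_0}(t)|+O(T^{-1/4}).
\]
The same bound holds for $r_1(t)$ with the cutoff $(v_{\tau(t+h)}-w_0)^*$. By \eqref{freeze} and \eqref{real}, replacing $\tau$ by $1/2$ changes these sums by a function $F$ with $\langle|F|^2\rangle\ll(\log T)^{-2}$. On $[0,\infty)$, the cutoff $v_{1/2}-w_0$ is bounded by $1$ in absolute value and is supported in $[1/2-3\eta,1/2+\eta]$. Therefore
\begin{equation}\label{rem}
\langle r_j^2\rangle\le16\eta+o(1)\qquad(j=0,1).
\end{equation}

Let $Z^*(t)$ denote the maximum in the statement of the proposition. By Cauchy's formula,
\[
Z^*(t)^2\ll\int_{|z|=40}\Big|\zeta\Big(\frac12+it+\frac z{\log T}\Big)\Big|^2\,|dz| .
\]
Apply Lemma \ref{AFE} at $s=1/2+it+z/\log T$, where $|\chi(s)|\ll1$. The two sums have the same absolute values as $S_w(t)$ with $w(x)=v_\tau(x)e^{-zx}$ and $w(x)=v_\tau(x)e^{\bar zx}$, where $\tau=\tau(\Im s)$. By \eqref{freeze} and \eqref{real}, there is a constant $C_1$, depending only on $A$, such that for large $T$
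\begin{equation}\label{max}
\langle(Z^*)^2\rangle\le C_1,\qquad\langle\Pi\,|Z_0Z_1|\rangle\le C_1 .
\end{equation}

We combine these estimates by means of the function
\[
\Psi=-Z_0Z_1-\frac{Z_0^2+Z_1^2}{20}-80(r_0^2+r_1^2)-\frac{(Z^*)^2}{100C_1}.
\]
By \eqref{corr}--\eqref{max},
\[
\langle\Psi\rangle\ge0.21-0.1-0.0256-0.01-o(1)=0.0744-o(1).
\]
Now fix $K\ge1$ with $C_1/K^2\le0.02$. Then fix $\ell\ge\max\{\ell_0(2A,K),\ell_1\}$, and then fix $\e$ so small that $\langle\Psi\rangle\ge0.07$ for large $T$. From here on, all implied constants depend only on $A$. In particular, $g_\lambda(u)\asymp g_L(u)$.

Let $\mc G=\{t\in[T,2T]:\Pi(t)\le K^2\}$ and $\Psi_+=\max\{\Psi,0\}$. Since $\Psi_+\le|Z_0Z_1|$, the complement of $\mc G$ contributes at most $C_1/K^2$ to $\langle\Psi\rangle$. Thus $\langle\mathbf 1_{\mc G}\Psi_+\rangle\ge0.05$, and \eqref{pw2} with $m=1$ gives
\begin{equation}\label{first}
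\int_{\mc G}\Psi_+\,dt\gg Te^{2u}g_L(u).
\end{equation}
The polynomials $D_0$, $D_2S_{w_0}^2$ and $D_2S_{w_0^*}^2$ have height $T^{1-3\eta}$. By Lemma \ref{MV}, \eqref{upper} and \eqref{Supper}, their mean squares on $[T,2T]$ are $O(\mc M)$. Hence \eqref{pw2} with $m=0$ and $m=2$ gives
\begin{equation}\label{others}
\meas\mc G\ll Tg_L(u),\qquad\int_{\mc G}(Z_0Z_1)^2\,dt\ll Te^{4u}g_L(u).
\end{equation}
For $c>0$, put
\[
\mc E=\{t\in\mc G:\Psi(t)>ce^{2u},\ |Z_0(t)Z_1(t)|\le c^{-1}e^{2u}\}.
\]
Then
\[
\int_{\mc G}\Psi_+\,dt\le ce^{2u}\meas\mc G+ce^{-2u}\int_{\mc G}(Z_0Z_1)^2\,dt+c^{-1}e^{2u}\meas\mc E .
\]
If $c=c(A)$ is small enough, then \eqref{first} and \eqref{others} yield $\meas\mc E\gg Tg_L(u)$. Since $Tg_L(u)\ge\sqrt T$, the same bound holds for $\mc E_u=\mc E\cap[T,2T-1]$.

Let $t\in\mc E_u$ and $\mu=\min\{|Z_0(t)|,|Z_1(t)|\}$. From $\Psi(t)>0$, we see that $Z_0Z_1<0$ and $\max\{|Z_0|,|Z_1|\}\le20\mu$ at $t$. Hence
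\[
80(r_0^2+r_1^2)+ce^{2u}+\frac{(Z^*)^2}{100C_1}\le|Z_0Z_1|\le\min\{20\mu^2,\ c^{-1}e^{2u}\}.
\]
It follows that $|r_0|,|r_1|\le\mu/2$, $\mu\gg e^u$ and $Z^*(t)\ll e^u$. So $Z(t)$ and $Z(t+h)$ have the signs of $Z_0(t)$ and $Z_1(t)$ respectively, and both are at least $\mu/2$ in absolute value. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Proposition \ref{prop1} with $A+2$ in place of $A$. Put $d=1+\log(a_3/a_2)$ and
\[
\mc U=\{u\in d\ZZ:|u|\le(A+2)L\}.
\]
On $\mc E_u$ we have $a_2e^u\le|Z(t)|\le a_3e^u$, so the sets $\mc E_u$ with $u\in\mc U$ are disjoint. For $t\in\mc E_u$, Cauchy's estimate gives
\begin{equation}\label{deriv}
\Big|\zeta'\Big(\frac12+it+\frac z{\log T}\Big)\Big|\le a_3e^u\log T\qquad(|z|\le19).
\end{equation}
Hence $|Z'|\le2a_3e^u\log T$ on $[t,t+h]$. By the intermediate value theorem, $Z$ maps $[t,t+h]\cap\mathscr S(T,B)$ onto a set containing $B\cap[-a_2e^u,a_2e^u]$. Therefore
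\[
\meas\big([t,t+h]\cap\mathscr S(T,B)\big)\ge\frac{\meas(B\cap[-a_2e^u,a_2e^u])}{2a_3e^u\log T}.
\]
The integral of the left side over $t\in\RR$ is $h\meas\mathscr S(T,B)$. Put $F(u)=e^{-u}g_L(u)$. Integrating over the union of the $\mc E_u$, we obtain
\begin{equation}\label{density}
\frac1T\meas\mathscr S(T,B)\gg\int_B\ \sum_{\substack{u\in\mc U\\ a_2e^u\ge|y|}}F(u)\,dy .
\end{equation}

Let $y\in B$ be nonzero, and put $V=\log|y|\le AL$. Every $u'\ge V$ with $|u'|\le(A+1)L$ is within $O(1)$ of some $u$ occurring in the sum, and then $F(u)\asymp F(u')$. So the sum in \eqref{density} is
\begin{equation}\label{trunc}
\gg\int_{\max\{V,-(A+1)L\}}^{(A+1)L}F(u)\,du .
\end{equation}
For large $T$, we have $F(u+L)\le F(u)/2$ when $u\ge AL$, and $F(u-L)\le F(u)/2$ when $u\le-AL$. Thus
\[
\int_{(A+1)L}^\infty F\le\int_{AL}^{(A+1)L}F,\qquad\int_{-\infty}^{-(A+1)L}F\le\int_{-(A+1)L}^{-AL}F .
\]
It follows that the integral in \eqref{trunc} is at least $\frac12\int_V^\infty F=f_T(y)$. Inserting this in \eqref{density} proves the theorem.
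\end{proof}

\section{\textbf{Proofs of Proposition \ref{prop2} and Theorem \ref{thm2}}}

No sign change is needed for Proposition \ref{prop2}, so an upper bound for a weighted mean square is enough.

\begin{proof}[Proof of Proposition \ref{prop2}]
We again use Section 2 with $2A$ in place of $A$. Let $\ell\ge\ell_1$, $\e=\eta/(6\ell+2)$ and $X=e^{\e/\alpha}$, so that $X\le T^\e$. Once $\ell$ is chosen, we take $\alpha_0\le1/10$ so small that $X$ is large. We have $\lambda=\log(1/\alpha)+O_\e(1)$. For now, let $u$ be any number with $|u|\le2A\lambda$.

By Lemmas \ref{MV} and \ref{model},
\[
\int_T^{2T}|D_0(t)|^2\,dt\gg T\mc M,\qquad\int_T^{2T}\Pi(t)|D_0(t)|^2\,dt\ll T\mc M,
\]
with constants independent of $\ell$. So we can fix $K=K(A)$ such that the set $\mc G=\{t\in[T,2T]:\Pi(t)\le K^2\}$ satisfies $\int_{\mc G}|D_0|^2\,dt\gg T\mc M$. Fix $\ell\ge\max\{\ell_0(2A,K),\ell_1\}$. By \eqref{pw2} with $m=0$,
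\begin{equation}\label{Glower}
\meas\mc G\gg Tg_\lambda(u).
\end{equation}

Let $s=1/2+\alpha+it$. Since $|\chi(s)|\ll T^{-\alpha}$, Lemma \ref{AFE} gives
\[
|\zeta(s)|\ll|S_{v_{\tau(t)},\alpha}(t)|+|S_{\tilde v_{\tau(t)},\alpha/2}(t)|+T^{-1/4},
\]
where $\tilde v_\tau(x)=v_\tau(x)T^{\alpha(3x/2-1)}$. For $x\le3/5$, we have $3x/2-1\le-1/10$. Hence each derivative of $\tilde v_\tau$ is bounded uniformly in $\alpha$ and $T$. Moreover, $\alpha\le1/\log X$, and $\prod_{p>X}(1+p^{-1-\alpha})\ll1$ because $\alpha\log X=\e$ is fixed. By \eqref{freeze}, Lemma \ref{MV}, \eqref{Supper} and \eqref{crude}, we obtain
\[
\int_T^{2T}|\zeta(1/2+\alpha+it)|^2|D_1(t)|^2\,dt\ll T\mc M .
\]
By \eqref{pw2} with $m=1$, it follows that
\[
\int_{\mc G}|\zeta(1/2+\alpha+it)|^2\,dt\ll Te^{2u}g_\lambda(u).
\]
In view of \eqref{Glower}, there is a constant $C_2=C_2(A)$ such that
\[
|\zeta(1/2+\alpha+it)|\le e^{u+C_2}
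\]
on at least half of $\mc G$.

Finally, let $|u|\le A\log(1/\alpha)$. If $\alpha_0$ is small enough, then $|u-C_2|\le2A\lambda$ and $g_\lambda(u-C_2)\asymp g_{\log(1/\alpha)}(u)$. Applying what we have shown to $u-C_2$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the identity
\begin{equation}\label{square}
e^{-2ku}g_\lambda(u)=e^{k^2\lambda}g_\lambda(u+k\lambda)\qquad(\lambda>0),
\end{equation}
and we apply both propositions with $A=k+1$.

First let $\delta=\alpha\log T\le1$. For $t\in\mc E_u$, the function $Z$ has a zero $t_0\in(t,t+h)$. By \eqref{deriv},
\[
|\zeta(1/2+\alpha+i(t_0+v))|\le a_3e^u(\alpha+v)\log T\qquad(0\le v\le1/\log T).
\]
Therefore
\[
\int_t^{t+2h}|\zeta(1/2+\alpha+iv)|^{-2k}\,dv\gg_k\frac{e^{-2ku}}{\log T}\int_0^1\frac{dx}{(\delta+x)^{2k}} .
\]
Let $d=1+\log(a_3/a_2)$. We integrate this inequality over $t$ in the disjoint sets $\mc E_u$ with $u\in d\ZZ$ and $|u+kL|\le\sqrt L$. By \eqref{square}, the sum of $e^{-2ku}g_L(u)$ over these $u$ is $\gg_k(\log T)^{k^2}$. Hence
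\[
I_{-k}(\alpha,T)\gg_k(\log T)^{k^2}\int_0^1\frac{dx}{(\delta+x)^{2k}}\gg_k\mathscr I_k(\alpha,T).
\]

Next let $1/\log T\le\alpha\le\alpha_0$, and put $\lambda=\log(1/\alpha)$. By Proposition \ref{prop2} and \eqref{square},
\begin{align*}
I_{-k}(\alpha,T)&=\frac{2k}T\int_\RR e^{-2ku}\meas\{t\in[T,2T]:|\zeta(1/2+\alpha+it)|\le e^u\}\,du\\
&\gg_k\int_{|u+k\lambda|\le\sqrt\lambda}e^{-2ku}g_\lambda(u)\,du\gg\alpha^{-k^2}.
\end{align*}

Finally, let $\alpha_0\le\alpha\le1$. The mean of $|\zeta(1/2+\alpha+it)|^2$ over $[T,2T]$ is $O_{\alpha_0}(1)$; see \cite[Chapter VII]{Ti}. By Jensen's inequality, $I_{-k}(\alpha,T)\gg_k1\gg_k\alpha^{-k^2}$. This covers all $0<\alpha\le1$.
\end{proof}

\end{document}
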